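\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\FF}{\mathbf F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\ac}{\operatorname{ac}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\df}{\bfseries}

\title{Presburger arithmetic and the decision problem\\ for local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the first-order theory of $\QQ_p$ is equivalent to Presburger arithmetic under polynomial-time reductions. The set of sentences true in all the fields $\QQ_p$ is decidable in elementary time, and the Ax--Kochen principle holds for all primes beyond a triply exponential bound. Positive characteristic behaves differently: neither the theory of $\FF_q((t))$ nor the theory of finite fields has an elementary decision procedure.
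\end{abstract}

\section{Introduction}

Let $p$ be a prime, $v$ the valuation of $\QQ_p$ and $\Gamma=\ZZ\cup\{+\infty\}$. This section presents the results and their background. The definitions are collected in Section~\ref{se:not}.

The $p$-adic polytopes of Darni\`ere \cite{Da1} are pull-backs by $v$ of subsets of $\Gamma^m$ cut out by linear inequalities and congruences. He went on to show that every semi-algebraic set is assembled from such pieces, up to homeomorphism \cite{Da2}. These results, like the cell decompositions of Cohen \cite{Co} and Denef \cite{De}, suggest that the definable geometry of a local field is no more complicated than that of its value group, that is, than Presburger arithmetic. Taken literally, this raises three questions.

\begin{description}
\item[(Dec)] \emph{Can $\QQ_p$ be decided at the same cost as $(\ZZ,+,<)$?} Cohen's procedure is primitive recursive. Egidi \cite{Eg} gave one in doubly exponential space, leaving a gap with the lower bound that comes from Presburger arithmetic \cite{Be}.
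\item[(Uni)] \emph{Can all primes be treated at once at elementary cost?} Ax \cite{Ax} proved that the sentences true in all $\QQ_p$ form a decidable set, by reduction to finite fields. For finite fields, Fried and Sacerdote \cite{FS} gave a primitive recursive procedure. Brown \cite{Br} bounded the exceptional primes in the Ax--Kochen principle \cite{AK}.
\item[(Pos)] \emph{Does anything similar hold for $\FF_q((t))$?} The decidability of this field is a long-standing open problem.
\end{description}

The answers are yes, yes and no.

\begin{theorem}\label{th:A}
For every prime $p$, the theory of $\QQ_p$ and Presburger arithmetic reduce to each other in polynomial time. The same holds when $p$, written in binary, is part of the input.
\end{theorem}

\begin{theorem}\label{th:B}
\begin{enumerate}
\item A sentence of length $L$ has the same truth value in $\QQ_p$ and in $\FF_p((t))$ for every prime $p>2^{2^{2^{O(L)}}}$.
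\item Whether a sentence holds in $\QQ_p$ for all $p$, or for all but finitely many $p$, is decidable in elementary time. The same is true for the prime fields $\FF_p$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:C}
For every prime power $q$, the theory of the field $\FF_q((t))$ is not decidable in elementary time. Neither is the theory of all finite fields.
\end{theorem}

We know of no earlier elementary bound for the theories in Theorem~\ref{th:B}(2), and of no earlier non-elementary lower bound for those in Theorem~\ref{th:C}. Together they show that Ax's decision problem is elementary for the prime fields but not for all finite fields. Theorem~\ref{th:B}(1) removes three exponentials from Brown's bound for Artin's conjecture on $p$-adic forms (Corollary~\ref{co:artin}). We do not settle the decidability of $\FF_q((t))$, and we claim nothing special to existential sentences, for which see \cite{Ch}.

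Section~\ref{se:one} contains two lemmas on polynomials in one variable. They are combined in Section~\ref{se:ext} into our main tool, the Extension Theorem. It gives Theorem~\ref{th:B}(1) and bounds for the Presburger sets $v(S)$ that underlie $p$-adic polytopes. Theorem~\ref{th:A} is proved in Section~\ref{se:dec} and Theorem~\ref{th:B}(2) in Section~\ref{se:all}. Section~\ref{se:pos} proves Theorem~\ref{th:C} and can be read independently.

\paragraph{Extension of leading terms.}
We compare two tuples through the leading terms of \emph{all} integer polynomials of bounded size, as in the bounded back-and-forth method of Ferrante and Rackoff \cite{FR}. Adding a coordinate costs only a fixed power of the size. This is because a single resultant, whose degree does not depend on the number of polynomials, decides whether a list of leading terms is attained. Moreover the new valuations all depend on one new integer, so that a quantifier over the field behaves like a quantifier over $\ZZ$. For finite fields of large characteristic, the point is that Galois closures never feed back into the elimination. In fixed positive characteristic such a feedback is unavoidable: the additive span of a definable finite set is definable, so each few quantifiers can exponentiate the size of a finite set.

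\section{Notation, definitions}\label{se:not}

Formulas are written with $0,1,+,-,\times$, the relation $x\mid y$ meaning $v(x)\le v(y)$, the connectives $\neg,\wedge,\vee$ and quantifiers. Their {\df length} is their number of symbols. In $\QQ_p$, $x\mid y$ says that $x^2+py^2$ is a square (that $x^3+2y^3$ is a cube if $p=2$), so Theorem~\ref{th:A} also holds in the language of rings. Theorem~\ref{th:C} is proved in the language of rings. A bound is {\df elementary} if it is at most a tower of exponentials of fixed height. Unless otherwise stated, the constants in $O(\cdot)$ are absolute and effective.

For a polynomial $P$ over $\ZZ$, let $\|P\|$ be the sum of the absolute values of its coefficients. Put
\[
\cP_m(D)=\{P\in\ZZ[X_1,\dots,X_m]:\deg P\le D,\ \|P\|\le2^D\}.
\]
Then $\cP_m(D)\cP_m(E)\subseteq\cP_m(D+E)$. The norm of a determinant is at most the product, over its rows, of the sums of the norms of the entries. Hence a resultant or subresultant coefficient of order $r$, formed with respect to $X=X_{m+1}$ from members of $\cP_{m+1}(D)$, lies in $\cP_m(rD)$. We use these facts without mention.

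Let $\cF_m(D)$ be the set of all members of $\cP_{m+1}(D)$ and of their iterated derivatives with respect to $X$. It is contained in $\cP_{m+1}(2D^2)$.

A sentence $\varphi$ of length $L$ has a prenex form with $n\le L$ quantifiers on $x_1,\dots,x_n$, whose atoms are $P=0$ or $P\mid Q$ with $P,Q\in\cP_n(L)$. We write $\varphi_j(x_1,\dots,x_j)$ for what remains after deleting the first $j$ quantifiers.

Let $K$, $K'$ be Henselian valued fields with value group $\ZZ$ and uniformisers $\pi$, $\pi'$. The valuation is extended to the algebraic closure $\overline K$, and to polynomials by taking the minimum over the coefficients. For $x\ne0$ let $\ac_M(x)$ be the class of $x\pi^{-v(x)}$ modulo $\pi^{M+1}$, and let $\ac_M(0)=0$. We work in one of two settings.
\begin{description}
\item[(I)] $K=K'=\QQ_p$, $\pi=\pi'=p$, and $M(D)=D$.
\item[(II)] $K$ and $K'$ have the same residue field, its characteristic exceeds every $D$ under consideration, and $M(D)=0$.
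\end{description}
In both settings $v(i)\le M(D)$ for $1\le i\le D$.

For integers $y,y'$ write $y\sim_Ny'$ if $y\equiv y'\pmod N$ and either $y=y'$, or both are $\ge N$, or both are $\le-N$. For $a\in K^m$ and $a'\in K'^m$ write $a\approx_Da'$ if for all $P,Q\in\cP_m(D)$
\begin{align*}
\ac_{M(D)}P(a)&=\ac_{M(D)}P(a'),\\
vP(a)-vQ(a)&\sim_{D!}vP(a')-vQ(a')\quad\text{when }P(a)Q(a)\ne0.
\end{align*}
The first condition implies that $P(a)=0$ if and only if $P(a')=0$. Finally, $\Lambda_a(D)$ denotes the set of the finite differences $vP(a)-vQ(a)$ with $P,Q\in\cP_m(D)$.

\section{Leading terms in one variable}\label{se:one}

In this section we fix $D\ge2$ and $a\in K^m$. We put $M=M(D)$ and $\cF=\cF_m(D)$, and write $P(X)$ for $P(a,X)$. A {\df labelling} is a family $t=(t_P)_{P\in\cF}$ in $K$. A point $\theta\in\overline K$ {\df fits} $P$ if
\[
t_P=P(\theta)=0,\qquad\text{or}\qquad t_P\ne0\ \text{ and }\ v\big(P(\theta)/t_P-1\big)>M.
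\]
For $\theta\in K$ this means that $P(\theta)$ and $t_P$ have the same $v$ and the same $\ac_M$. Let $B(a,t)$ be the set of the $\theta\in\overline K$ which fit every $P\in\cF$.

The first lemma is a valued form of Thom's lemma. This use of derivatives goes back to \cite{Co,De}; see also \cite{Fl}.

\begin{lemma}\label{le:thom}
If $B(a,t)$ is not empty, it contains a point $x\in K$. More precisely, there is $Q\in\cF$, of degree $\delta\ge1$ in $X$ at $a$, such that $Q',\dots,Q^{(\delta)}$ have non-zero labels, $x$ is a simple root of $Q-t_Q$, and no other root of $Q-t_Q$ fits $Q',\dots,Q^{(\delta)}$.
\end{lemma}

\begin{proof}
Let $P\in\cF$ be non-constant, and let $\theta$ and $\theta+h$, with $h\ne0$, fit all the derivatives $P',P'',\dots$ We claim that $P'(\theta)\ne0$ and
\begin{equation}\label{eq:dom}
v\big(P^{(i)}(\theta)h^i/i!\big)>v\big(P'(\theta)h\big)\qquad(i\ge2).
\end{equation}
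This is clear if $P$ has degree $1$. Otherwise, the claim for $P'$ shows that $P'(\theta+h)-P'(\theta)$ has the finite valuation $v(P''(\theta)h)$. Since both points fit $P'$, its label is non-zero and $v(P''(\theta)h)>vP'(\theta)+M$. The claim for $P'$ also gives
\[
v\big(P^{(i)}(\theta)h^i/i!\big)\ge v\big(P''(\theta)h^2\big)-v(i),
\]
and (\ref{eq:dom}) follows. In particular $P$ is injective on the set of points which fit its derivatives.

Now take $\theta\in B(a,t)$. If some non-constant member of $\cF$ has label $0$, let $Q$ be one of least degree and put $x=\theta$. Otherwise choose a non-constant $Q$ which maximises $\rho=M+v(t_Q)-v(t_{Q'})$. If $v(h)>\rho$ then $v(P'(\theta)h)>vP(\theta)+M$ for every non-constant $P\in\cF$. Apply this to the successive derivatives of $P$, and use $v(i!)\le(i-1)M$. We obtain (\ref{eq:dom}) again, hence $\theta+h\in B(a,t)$. The element $h_0=(t_Q-Q(\theta))/Q'(\theta)$ has valuation $>\rho$. If $h_0=0$, put $x=\theta$. If not, the polynomial
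\[
\big(Q(\theta+h_0Y)-t_Q\big)\big/\big(Q'(\theta)h_0\big)
\]
reduces to $Y-1$, so it has a root $y$ of valuation $0$. Put $x=\theta+h_0y$.

In all cases $x\in B(a,t)$ is a simple root of $Q-t_Q$. By injectivity it is the only root which fits the derivatives of $Q$. So it is separable over $K$ and fixed by the Galois group, which preserves $v$. Thus $x\in K$.
\end{proof}

Next we test whether $B(a,t)$ is empty. Given an integer $r$, put
\[
(s_P,G_P)=(t_P,\ P/t_P-1)\ \text{ if }t_P\ne0,\qquad
(s_P,G_P)=(\pi^r,\ P/\pi^r)\ \text{ if }t_P=0.
\]
With new variables $u_0,w_0,u_P,w_P$, let $U=\sum u_PG_P$ and $V=\sum w_PG_P$. Both have degree $D$ in $X$, because $X^D\in\cF$. Let
\[
\Phi=\Res_X(u_0+U,\ w_0+V),\qquad\Phi^0=\Phi|_{u_0=w_0=0}.
\]
Note that $\Phi\ne0$. The next lemma is, for a rational curve, a case of the classical comparison between Chow forms and distances (see \cite{Ph}).

\begin{lemma}\label{le:res}
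\begin{enumerate}
\item If $\theta\in B(a,t)$ then $v(\Phi^0)>v(\Phi)$ for every $r$. If moreover $P(\theta)=t_P$ for all $P$, then $\Phi^0=0$.
\item If $v(\Phi^0)>v(\Phi)+2DM$ for all large $r$, then $B(a,t)\ne\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The polynomial $\Phi$ vanishes at $u_0=-U(\theta)$, $w_0=-V(\theta)$. These two linear forms have positive valuation, and they are zero under the additional assumption.

(2) Fix a large $r$ and suppose that $\min_PvG_P(\theta)\le M$ for all $\theta\in\overline K$. By model completeness of algebraically closed valued fields, this remains true in every valued extension of $K$. Let $\Phi^1=\Phi|_{u_0=0}$. Up to a non-zero factor independent of $w_0$, it is the product of the $w_0+V(\theta)$ over the $D$ roots $\theta$ of $U$. These roots are algebraic over $K(u)$, so $vV(\theta)=\min_PvG_P(\theta)\le M$. Hence
\[
vV(\theta)\le\min(0,vV(\theta))+M=v(w_0+V(\theta))+M,
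\]
and $v(\Phi^0)\le v(\Phi^1)+DM$. Expanding $\Phi$ over the roots of $w_0+V$ gives in the same way $v(\Phi^1)\le v(\Phi)+DM$. This contradicts the hypothesis.

So for every large $r$ there is $\theta_r\in\overline K$ with $vG_P(\theta_r)>M$ for all $P$. If some non-constant $P$ has label $0$, a subsequence of $(\theta_r)$ converges to a root of $P$, and this root lies in $B(a,t)$. Otherwise $\theta_r\in B(a,t)$ for large $r$.
\end{proof}

To use this criterion, expand the universal resultant
\[
\Res_X\Big(u_0+\sum u_PP,\ w_0+\sum w_PP\Big)=\sum C_{\alpha\beta}\,u^\alpha w^\beta .
\]
Here $|\alpha|=|\beta|=D$, and $C_{\alpha\beta}$ is a sum of at most $(D!)^2$ determinants of order $2D$. So $C_{\alpha\beta}\in\cP_m(D^{O(1)})$, however large $\cF$ is. We call
\[
\tau_{\alpha\beta}=C_{\alpha\beta}(a)\prod_Ps_P^{-\alpha_P-\beta_P}
\]
the {\df terms} of $(a,t)$.

\begin{remark}\label{re:terms}
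The polynomial $\Phi$ is obtained from $\sum\tau_{\alpha\beta}u^\alpha w^\beta$ by the unimodular substitution $u_0\mapsto u_0-\sum_{t_P\ne0}u_P$, and likewise for $w_0$. Therefore $v(\Phi)$ is the least valuation of a term. Each coefficient of $\Phi^0$ is an integer linear combination of terms, and this combination depends only on which labels vanish.
\end{remark}

\section{The Extension Theorem}\label{se:ext}

We first show that the valuations contributed by a new coordinate depend on a single integer.

\begin{lemma}\label{le:values}
Let $E\ge2$. There is $E_1=E^{O(1)}$, $E_1\ge E$, with the following property. For all $a\in K^m$ and $x\in K$ there is $\gamma\in\ZZ$ such that every finite value $y=vP(a,x)$, $P\in\cP_{m+1}(E)$, satisfies
\begin{equation}\label{eq:val}
ey=k\gamma+\lambda\qquad\text{with }1\le e\le E_1,\quad0\le k\le E_1,\quad\lambda\in\Lambda_a(E_1).
\end{equation}
Consequently, for $a\in\QQ_p^m$ the members of $\cP_m(E)$ take at most $E^{O(1)^{m+1}}$ distinct valuations at $a$.
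\end{lemma}

\begin{proof}
Among the roots in $\overline K$ of the non-zero polynomials $P(a,X)$, $P\in\cP_{m+1}(E)$, choose $b$ with $\rho=v(x-b)$ maximal. Say $b$ is a root of $T(a,X)$. Write $P(a,X)=\sum_iP_i(a,b)(X-b)^i$, where $P_i\in\cP_{m+1}(2E)$.

Truncate $T$ to its degree at $a$. Then $P_i(a,b)$ is a root of $\Res_X(T,Z-P_i)$, which at $a$ is a non-zero polynomial in $Z$ of degree $\le E$. If $P_i(a,b)\ne0$, two monomials of this polynomial have the same finite valuation at that root. So
\[
e\cdot vP_i(a,b)\in\Lambda_a(E^{O(1)})\quad\text{for some }1\le e\le E.
\]
If $\rho=+\infty$, this gives (\ref{eq:val}) with $k=0$.

Otherwise every root $b'$ of $P(a,X)$ satisfies $v(x-b')=\min(\rho,v(b-b'))$, by maximality of $\rho$. Hence $vP(a,x)=\min_i(vP_i(a,b)+i\rho)$, and $ey=ei\rho+\lambda$ for some $i\le E$ and $\lambda\in\Lambda_a(E^{O(1)})$. For $P=T$ we have $i\ge1$. Thus $\gamma=q\rho$ is an integer for some $1\le q\le E^2$, and multiplying by $q$ gives (\ref{eq:val}).

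Let $\nu_m(E)$ be the largest possible number of finite valuations. Then $\nu_0(E)\le E+1$ and $\nu_{m+1}(E)\le E_1(E_1+1)\nu_m(E_1)^2$. The last assertion follows.
\end{proof}

The next lemma is the usual back-and-forth step for Presburger arithmetic (compare \cite{FR}).

\begin{lemma}\label{le:pres}
Let $F,N\ge1$ and let $N'$ be a multiple of $3F^2F!\,N$. Let $\lambda\mapsto\lambda'$ map a finite non-empty set $\Lambda\subset\ZZ$ to $\ZZ$. Assume that $k\lambda+l\mu\sim_{N'}k\lambda'+l\mu'$ for $\lambda,\mu\in\Lambda$ and $|k|,|l|\le F$. Then for every $\gamma\in\ZZ$ there is $\gamma'\in\ZZ$ such that $|\gamma'|\le\max|\lambda'|+2N$ and
\[
k\gamma+\lambda\sim_Nk\gamma'+\lambda'\qquad(\lambda\in\Lambda,\ |k|\le F).
\]
\end{lemma}

\begin{proof}
Consider the points $z=-\lambda/k$ and $z'=-\lambda'/k$ for $0<|k|\le F$. We have $z'-z\in N\ZZ$. Two differences $z_1-z_2$ and $z_1'-z_2'$ are either equal, or of the same sign and both at least $3N$ in absolute value.

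If $|\gamma-z|\le N$ for some $z$, put $\gamma'=\gamma+z'-z$. If not, and $\gamma$ lies between consecutive points $z_-<z_+$ with $z_+'-z_-'=z_+-z_-$, put $\gamma'=\gamma+z_-'-z_-$. In the remaining case, the interval corresponding to that of $\gamma$ is unbounded or has length $\ge3N$. Choose in it $\gamma'\equiv\gamma\pmod N$, at distance between $N$ and $2N$ from one end and at least $N$ from the other.

In every case $\gamma'\equiv\gamma\pmod N$, and for each $z$ the numbers $\gamma-z$ and $\gamma'-z'$ are equal, or of the same sign and both at least $N$ in absolute value. This proves the lemma for $k\ne0$. The case $k=0$ is part of the hypothesis.
\end{proof}

\begin{theorem}[Extension]\label{th:ext}
There is an absolute constant $c$ such that the following holds in settings (I) and (II). Let $D\ge2$, $D'=D^c$ and $a\approx_{D'}a'$. Then for every $x\in K$ there is $x'\in K'$ with $(a,x)\approx_D(a',x')$.

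Moreover, let $W$ bound the absolute values of the finite $vP(a')$, $P\in\cP_m(D')$. Then $x'$ is given by Lemma~\ref{le:thom} for a labelling $t'$ of $\cF_m(D)$ whose non-zero entries satisfy $|v(t'_P)|\le D'(W+D'!)$. In setting (I) these entries have the form $\eta p^y$, with $\eta$ an integer prime to $p$ and $0<\eta<p^{2D^2+1}$.
\end{theorem}

\begin{proof}
Put $\cF=\cF_m(D)$ and $M=M(D)$. Choose $E=D^{O(1)}$ with $E>2D^2$, such that $\cP_{m+1}(E)$ contains every product of at most $2D$ members of $\cF$ and at most one $C_{\alpha\beta}$. Take $E_1$ and $\gamma$ from Lemma~\ref{le:values}, and put $F=3E_1^3$ and $N=E!\,F!$. Choose $c$ so that $D'\ge3F^2+2F+E$. Then $D'!$ is a multiple of $3F^2F!\,N$.

\medskip\noindent\emph{Step 1: transporting the valuations.}
For $\lambda=vP(a)-vQ(a)$ in $\Lambda_a(F)$, put $\lambda'=vP(a')-vQ(a')$. An integer combination $\sum k_i\lambda_i$ with $\sum|k_i|\le2F$ is a difference of valuations of two members of $\cP_m(2F^2)$. So it is $\sim_{D'!}$ to $\sum k_i\lambda_i'$. In particular $\lambda'$ is well defined, and $\lambda\mapsto\lambda'$ preserves linear relations of that size. Lemma~\ref{le:pres} provides $\gamma'$.

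For $y$ as in (\ref{eq:val}) put $y^*=(k\gamma'+\lambda')/e$. This is an integer, because $e$ divides $N$. Take three such values $y_i$, with denominators $e_i$, and let $e=e_1e_2e_3$. For any signs, $e\sum\pm y_i$ has the form $k\gamma+\lambda$ with $|k|\le F$ and $\lambda\in\Lambda_a(F)$. Also $e\sum\pm y_i^*=k\gamma'+\lambda'$. Since $e\cdot E!$ divides $N$, we get
\begin{equation}\label{eq:star}
\pm y_1\pm y_2\pm y_3\ \sim_{E!}\ \pm y_1^*\pm y_2^*\pm y_3^*.
\end{equation}
The value $0$, with $0^*=0$, is allowed here. Hence $y^*$ does not depend on the representation (\ref{eq:val}), and $y_1+y_2=y_3$ implies $y_1^*+y_2^*=y_3^*$. If $P$ does not involve $X$, then $(vP(a))^*=vP(a')$. Finally $|y^*|\le E_1(2W+2N)+2W\le D'(W+D'!)$.

\medskip\noindent\emph{Step 2: realising the labels.}
Let $t_P=P(a,x)$ for $P\in\cF$. Put $t'_P=0$ if $t_P=0$. Otherwise choose $t_P'\in K'$ with
\[
v(t'_P)=v(t_P)^*,\qquad\ac_{2DM}(t_P')=\ac_{2DM}(t_P).
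\]
In setting (I) we take it of the stated form. Corresponding terms $\tau$ of $(a,t)$ and $\tau'$ of $(a',t')$ then have the same $\ac_{2DM}$.

The quotient of two non-zero terms of $(a,t)$ has valuation $lr+y_1-y_2$. Here $l\in\ZZ$, and each $y_i$ is the valuation of a product of one $C_{\alpha\beta}(a)$ and at most $2D$ non-zero labels. By Step 1 the corresponding quotient for $(a',t')$ has valuation $lr+y_1^*-y_2^*$. Since $E!>2DM$, for large $r$ these two valuations are equal, or both $>2DM$, or both $<-2DM$.

Fix a large $r$ and a term $\tau_0$ of least valuation. Then $\tau_0'$ also has least valuation, and each $\tau/\tau_0$ has the same class as $\tau'/\tau_0'$ modulo the $(2DM+1)$-th power of the maximal ideal. For $(a,t)$ we have $\Phi^0=0$ by Lemma~\ref{le:res}(1). So for $(a',t')$, Remark~\ref{re:terms} gives $v(\Phi^0)>v(\Phi)+2DM$. Lemmas~\ref{le:res}(2) and~\ref{le:thom} yield $x'\in K'\cap B(a',t')$. By (\ref{eq:star}), $(a,x)\approx_D(a',x')$.
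\end{proof}

Given a prenex formula of length $L\ge2$ in the variables $x_1,\dots,x_n$, we put from now on
\[
D_j=L^{c^{\,n-j}}\qquad(0\le j\le n).
\]
The relation $\approx_{D_n}$ preserves the atoms. Applying Theorem~\ref{th:ext} in both directions, we get by descending induction on $j$:
\begin{equation}\label{eq:ef}
a\approx_{D_j}a'\quad\Longrightarrow\quad\big(K\models\varphi_j(a)\iff K'\models\varphi_j(a')\big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:B}(1)]
Let $p>2^{D_0}$. A non-zero integer of absolute value $\le2^{D_0}$ is a unit in $\ZZ_p$ and in $\FF_p[[t]]$, with the same residue. So the empty tuples are $\approx_{D_0}$ in setting (II), and (\ref{eq:ef}) applies.
\end{proof}

\begin{corollary}\label{co:artin}
If $d\ge2$ and $p>2^{2^{2^{d^{O(d)}}}}$, every form of degree $d$ in more than $d^2$ variables over $\QQ_p$ has a non-trivial zero.
\end{corollary}

\begin{proof}
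For $d^2+1$ variables this is a sentence of length $d^{O(d)}$. It holds in $\FF_p((t))$ by Lang's theorem \cite{La}.
\end{proof}

For comparison, the bound of \cite{Br} is a tower of five $2$'s topped by $11^{d^{4d}}$.

\begin{remark}
We do not know whether Theorem~\ref{th:B}(1) is optimal. The equation $y=x^{2^{2^k}}$ can be written with length $O(k)$, by the usual device for composing a map with itself. So every prime factor of the Fermat number $2^{2^{2^k}}+1$ is exceptional for a sentence of length $O(k)$. These factors exceed $2^{2^k}$, hence at least two exponentials are needed.
\end{remark}

The Extension Theorem also bounds the data of the discrete sets on which the polytopes of \cite{Da1} are modelled.

\begin{corollary}
Let $S\subseteq\QQ_p^m$ be defined by a formula of length $L\ge m$ without parameters. There is $E=2^{2^{O(L)}}$ such that $v(S)\cap\ZZ^m$ is a Boolean combination of congruences modulo $E!$ and of linear inequalities with coefficients at most $E$ and constant terms at most $E!$ in absolute value.
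\end{corollary}

\begin{proof}
By (\ref{eq:ef}) there is $D=2^{2^{O(L)}}$ such that the truth of $\gamma\in v(S)$ depends only on the $\approx_D$-class of $p^\gamma=(p^{\gamma_1},\dots,p^{\gamma_m})$. Put $E=10D$. It suffices to show that $p^\gamma\approx_Dp^{\gamma'}$ when $\alpha\cdot\gamma\sim_{E!}\alpha\cdot\gamma'$ for all $\alpha\in\ZZ^m$ with $\sum|\alpha_i|\le2D$.

Order the at most $2^D$ monomials of $P\in\cP_m(D)$ by the values $\alpha\cdot\gamma$ of their exponents. Cut this list at every gap larger than $2D$. The blocks, and the gaps inside them, are the same for $\gamma'$. If the sum of a block is non-zero, its valuation exceeds the last value in the block by at most $D$. So the first such block determines $\ac_DP(p^\gamma)$, and it gives $vP(p^\gamma)=\alpha\cdot\gamma+k$ with $0\le k\le2^D(2D+1)+D$. The same $\ac_D$, $\alpha$ and $k$ occur for $\gamma'$, and the claim follows.
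\end{proof}

\section{The decision problem for $\QQ_p$}\label{se:dec}

Berman \cite{Be} proved that Presburger arithmetic is complete, under polynomial-time reductions, for the following class: the problems solved, on inputs of size $L$, by an alternating Turing machine in time $2^{2^{L^{O(1)}}}$ with at most $L$ alternations. The value group is interpreted in $\QQ_p$. So Theorem~\ref{th:A} follows from the next result.

\begin{theorem}\label{th:alg}
Let $p$ be a prime and $\varphi$ a sentence, of total size $L$. An alternating machine decides whether $\QQ_p\models\varphi$ in time $2^{2^{O(L)}}$ with at most $L$ alternations.
\end{theorem}

\begin{proof}
We work in setting (I). The witnesses are algebraic numbers whose valuations may be triply exponential, so we cannot write their digits. We name them by leading terms instead.

\medskip\noindent\emph{Codes.}
Put $W_j=(D_0!)^{Cnj}$, where $C$ is a large absolute constant. Let $a=(x_1,\dots,x_j)$ be already coded, and let $D=D_{j+1}$. A {\df code} over $a$ consists of some $Q\in\cF_j(D)$, of degree $\delta\ge1$ in $X$ at $a$, and of numbers $t_0,\dots,t_\delta$. Each $t_i$ is $\eta_ip^{y_i}$ with $p\nmid\eta_i$, $0<\eta_i<p^{2D^2+1}$ and $|y_i|\le W_{j+1}$, except that $t_0$ may be $0$. The exponents are written in binary, so a code has $2^{2^{O(L)}}$ bits. The code is {\df valid} if exactly one root $\theta$ of $Q(a,X)-t_0$, counted with multiplicity, satisfies
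\begin{equation}\label{eq:sel}
v\big(Q^{(i)}(a,\theta)/t_i-1\big)>D\qquad(1\le i\le\delta).
\end{equation}
This root is fixed by the Galois group, so it lies in $\QQ_p$. It is the point $x_{j+1}$ that is coded.

The field $\QQ(a)$ has degree at most $D_0^j$. The absolute logarithmic height of a root of a polynomial is at most the height of its coefficient vector plus $\log2$. By induction, the $x_i$ therefore have height at most $D_0^{O(n)}W_j\log p$. Liouville's inequality then bounds the finite $|vP(a)|$, $P\in\cP_j(D_j)$, by $D_0^{O(n)}W_j$.

Apply Theorem~\ref{th:ext} with $a'=a$. If $C$ is large enough, it gives for every $x\in\QQ_p$ a validly coded $x'$ with $(a,x)\approx_D(a,x')$. By (\ref{eq:ef}), every quantifier of $\varphi$ may thus be restricted to valid codes. The machine guesses the codes, existentially or universally according to the quantifier. It remains to test their validity and to evaluate the atoms, deterministically.

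\medskip\noindent\emph{Computing valuations.}
Let $\cS=\ZZ[z,z^{-1}]$, whose elements are stored as lists of non-zero monomials and evaluated at $z=p$. We view $t_i$ as $\eta_iz^{y_i}$. We compute $vP(x_1,\dots,x_j)$ for $P\in\cS[X_1,\dots,X_j]$, by recursion on $j$.

For $j=0$ this takes polynomial time, as in \cite[\S4]{BF}. One moves the powers of $p$ into the exponents and adds two terms of least exponent, repeating until the least exponent is attained only once or no term is left.

To pass from $j$ to $j+1$, truncate $Q$ to degree $\delta$ and put
\[
S=\sum_{i=1}^\delta u^i\big(Q^{(i)}-t_i\big)z^{-y_i-D},\qquad
\Psi=\Res_X(Q-t_0,\ Z-S-wP).
\]
At $a$, the polynomial $\Psi(Z,u,w)$ is a non-zero constant times
\[
\prod_\theta\big(Z-S(a,\theta,u)-wP(a,\theta)\big),
\]
where $\theta$ ranges over the roots of $Q-t_0$. Condition (\ref{eq:sel}) says that $vS(a,\theta,u)>0$. Let $v_r$ be the Gauss valuation which gives the weights $0,0,-r$ to $Z,u,w$. Comparing the factors, we see that for a valid code
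\[
vP(a,x_{j+1})>r\iff v_r(\Psi|_{Z=0})>v_r(\Psi).
\]
The valuations of the coefficients of $\Psi$ are computed at level $j$. Both sides of the last inequality are then minima of known affine functions of $r$. Binary search finds $vP(a,x_{j+1})$, or shows that it is $+\infty$.

Validity is tested in the same way. We first find the degree of $Q$ at $a$. The number of roots satisfying (\ref{eq:sel}) is then the least $i$ for which the coefficient of $Z^i$ in $\Psi|_{w=0}$ has minimal valuation.

\medskip\noindent\emph{Running time.}
Determinants are computed by a division-free algorithm with polynomially many ring operations. Every exponent of $z$ that occurs is an integer combination of $1$ and of the $y_i$ of the codes. Let $B$ bound the degrees, the bit lengths of the integer coefficients, and the sums of the absolute values of the coefficients in these combinations. Each level of the recursion raises $B$ to a fixed power and multiplies the number of calls by $B^{O(1)}$. So we may take $B=2^{2^{O(L)}}$ throughout.

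We must still bound the number of distinct exponents. For valid codes, each $y_i$ is the valuation of $Q^{(i)}$ at the coded point. Every exponent is thus the sum of an integer of absolute value $\le B$ and of an element of $\Lambda_x(BD_0)$, where $x$ is the coded tuple. By Lemma~\ref{le:values} there are $2^{2^{O(L)}}$ such numbers. So all the polynomials that occur have $2^{2^{O(L)}}$ monomials, and the computation takes time $2^{2^{O(L)}}$. A code whose validity test exceeds this time bound is therefore invalid, and the machine treats it as such.
\end{proof}

\section{All primes at once}\label{se:all}

We first pass from $\QQ_p$ to $\FF_p$, and then bound the dependence on $p$.

\begin{lemma}\label{le:red}
From a sentence $\varphi$ one can compute in elementary time a sentence $\varphi^*$ in the language of rings such that $\QQ_p\models\varphi$ if and only if $\FF_p\models\varphi^*$, for every $p>2^{D_0}$.
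\end{lemma}

\begin{proof}
Use setting (II) with $K=K'=\QQ_p$. Put $W_0=0$ and $W_{j+1}=D_j(W_j+D_j!)$. The {\df table} of $a\in\QQ_p^j$ is the pair of lists $\omega=(vP(a))$ and $\xi=(\ac_0P(a))$, indexed by $\cP_j(D_j)$. For each $\omega$ whose finite entries lie in $[-W_j,W_j]$, we construct a formula $\varphi_{j,\omega}$, independent of $p$, such that
\[
\QQ_p\models\varphi_j(a)\iff\FF_p\models\varphi_{j,\omega}(\xi)
\]
for every $a$ with table $(\omega,\xi)$. For $j=n$ the atoms can be read from $\omega$.

Suppose that $\varphi_j$ is $\exists x\,\varphi_{j+1}$; the other case is dual. Let $(\omega',\xi')$ be a list of valuations and leading coefficients indexed by $\cF_j(D_{j+1})$. By Lemmas~\ref{le:thom} and~\ref{le:res} with $M=0$, it is attained at some point $(a,x)$ if and only if $v(\Phi^0)>v(\Phi)$ for all large $r$. For large $r$, the lists $\omega$ and $\omega'$ determine the terms of least valuation. By Remark~\ref{re:terms}, the condition is then a system of polynomial equations over $\ZZ$ in $\xi$, $\xi'$ and the inverses of the non-zero entries of $\xi'$. Write it, together with the requirement that $\xi'$ vanishes exactly where $\omega'$ is infinite, as a formula $R_{\omega,\omega'}(\xi,\xi')$.

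By Theorem~\ref{th:ext} with $a'=a$, only the lists $\omega'$ bounded by $W_{j+1}$ are needed. Take for $\varphi_{j,\omega}$ the disjunction over these $\omega'$ of
\[
\exists\xi'\,\big(R_{\omega,\omega'}(\xi,\xi')\wedge\varphi_{j+1,\omega'}(\xi')\big),
\]
where the last formula uses only the entries indexed by $\cP_{j+1}(D_{j+1})$. Each of the $n$ steps multiplies the size by a factor which is elementary in $L$. The table of the empty tuple does not depend on $p$, and substituting it gives $\varphi^*$.
\end{proof}

The next proof combines Galois stratification \cite{FS} with a cylindrical decomposition in the manner of Collins \cite{Cl}. Its cells are defined by subresultants only, so that the Galois closures, whose degrees are factorial, do not affect the next projection.

\begin{proposition}\label{pr:frob}
Let $\psi$ be a sentence of length $L$ in the language of rings. There is an elementary bound $B=B(L)$ and a Galois extension $E/\QQ$, of degree at most $B$ and unramified at the primes $p>B$, such that for $p>B$ the truth of $\psi$ in $\FF_p$ depends only on the Frobenius class of $p$ in $\mathrm{Gal}(E/\QQ)$.
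\end{proposition}

\begin{proof}
Let $\psi$ have $n$ quantifiers. Put $\Delta_n=\max(L,2)$ and $\Delta_j=\Delta_{j+1}^{Cn}$, where $C$ is a large absolute constant. Let $\cP_j=\cP_j(\Delta_j)$ and
\[
r=\max_{j\ge1}\Delta_j\,|\cP_j|,\qquad\ell=(2r+1)^n,\qquad B=\max\big(2^{\Delta_0},\ (3(r+1)\ell!)^2\big).
\]
These numbers are elementary in $L$.

\medskip\noindent\emph{Cells.}
We partition affine $j$-space over $\ZZ[1/B!]$ into {\df cells}. These are connected locally closed subschemes, smooth over $\ZZ[1/B!]$, on which each member of $\cP_j$ is either zero or invertible. For $j=0$ there is one cell.

Let $S$ be a cell of level $j<n$. Let $\Pi$ be a product of at most two members of $\cP_{j+1}$, neither of which vanishes identically on $\mathbf A^1_S$. The coefficients of $\Pi$, and the subresultant coefficients of its truncations and their derivatives, lie in $\cP_j$. So $\Pi$ and $\gcd(\Pi,\Pi')$ have constant degree on $S$. One of the subresultants, made monic, equals this gcd at every point, and it divides $\Pi$ because $S$ is reduced. The quotient has simple roots at every point, since the residue characteristics are $0$ or larger than $\deg\Pi$. Thus the reduced zero set $Z_\Pi$ is finite \'etale over $S$.

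In particular $Z_P$ and $Z_Q$ are open and closed in $Z_{PQ}$. So the union $Z_S$ of all the $Z_P$ is finite \'etale over $S$, of degree at most $r$, and each $Z_P$ is a union of components of $Z_S$. The cells over $S$ are the connected components of $Z_S$ and the complement $U=\mathbf A_S^1\setminus Z_S$.

Choose an integer $0\le i\le\Delta_{j+1}|\cP_{j+1}|$ which lies outside $Z_S$ at the generic point of $S$. We have $\log i\le\Delta_{j+1}^{O(n)}$, so the polynomials $P(X_1,\dots,X_j,i)$ with $P\in\cP_{j+1}$ lie in $\cP_j$. Hence $X=i$ defines a section $\sigma:S\to U$.

\medskip\noindent\emph{Covers.}
We attach to each cell a finite \'etale cover $\Omega_S\to S$, by descending induction. At level $n$ put $\Omega_S=S$. At lower levels put
\[
\Omega_S=Z_S\ \sqcup\ \bigsqcup_Z\Omega_Z\ \sqcup\ \sigma^*\Omega_U,
\]
where $Z$ ranges over the components of $Z_S$. All these covers have degree at most $\ell$. Let $G_S$ be the group of the Galois closure of $\Omega_S$. Each $a\in S(\FF_p)$ has a Frobenius class $\Fr(a)$ in $G_S$.

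We claim that if $a\in S(\FF_p)$ and $a'\in S(\FF_{p'})$ satisfy $\Fr(a)=\Fr(a')$, then they give the same truth value to $\psi_j$. For $j=0$ this is the proposition. For $j=n$ it is clear. By descending induction and symmetry, it suffices to find, for each $x\in\FF_p$, some $x'\in\FF_{p'}$ such that $(a,x)$ and $(a',x')$ lie in the same cell and have the same Frobenius class.

\medskip\noindent\emph{Case 1: $(a,x)$ lies in a component $Z$ of $Z_S$.}
Let $T\to S$ be the Galois closure of $\Omega_S$. Choose geometric points of $T$ over $a$ and $a'$ with the same Frobenius element. The cover $\Omega_S$ splits over $T$. This identifies its fibres over $a$ and $a'$, compatibly with Frobenius and with the map $\Omega_Z\to Z$. So the fixed point $x$ corresponds to a fixed point $x'$ of $Z$, which is rational over $\FF_{p'}$. The $S$-morphism $T\to Z$ through these two points splits $\Omega_Z$. Hence their Frobenius classes in $G_Z$ agree.

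\medskip\noindent\emph{Case 2: $(a,x)\in U$.}
Let $Y\to U$ be the Galois closure of $\Omega_U$, with group $G=G_U$. Its order divides $\ell!$, so it is invertible on $S$. The complement of $U$ in $\mathbf P^1_S$ is finite \'etale over the regular scheme $S$. By Abhyankar's lemma \cite[XIII, \S5]{SGA}, the normalisation of $\mathbf P^1_S$ in $Y$ is smooth and proper over $S$. Its Stein factorisation $S'\to S$ is therefore finite \'etale \cite[X, 1.2]{SGA}. It is Galois, with group $G/H$ for a normal subgroup $H$, and $H$ is the stabiliser of every component of every geometric fibre of $Y\to S$.

The classes $\Fr(a,x)$ and $\Fr(\sigma(a))$ have the same image in $G/H$, namely the Frobenius class of $a$ for $S'\to S$. Since $\sigma^*\Omega_U$ is part of $\Omega_S$, we also have $\Fr(\sigma(a))=\Fr(\sigma(a'))$. So if $g\in\Fr(a,x)$, its image in $G/H$ is a Frobenius element of $a'$.

Consequently the twist by $g$ of the curve $Y_{a'}$ has a geometrically irreducible component defined over $\FF_{p'}$. Put $N=(r+1)|G|$. By the tame Riemann--Hurwitz formula, the smooth completion of this component has genus at most $N$, and it has at most $N$ points outside $Y_{a'}$. As $p'>(3N)^2$, Weil's bound gives a rational point on the component itself. Its image $(a',x')\in U(\FF_{p'})$ has Frobenius class $\Fr(a,x)$.
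\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:B}(2)]
Apply Proposition~\ref{pr:frob} to the sentence $\varphi^*$ of Lemma~\ref{le:red}, and increase $B$ so that $B\ge2^{D_0}$. Adjoin to $E$ the square roots of all the primes up to $B$. The resulting Galois extension $E'$ is ramified exactly at these primes, and its degree is elementary in $L$. So its discriminant $d_{E'}$ is elementary in $L$ as well \cite[\S1]{Se}.

By \cite[Theorem~1.1]{LMO}, every conjugacy class of $\mathrm{Gal}(E'/\QQ)$ is the Frobenius class of an unramified prime $p\le2|d_{E'}|^{O(1)}$. Hence there is an elementary $B'$ such that every class of $\mathrm{Gal}(E/\QQ)$ is attained by a prime in $(B,B']$. Each class is also attained by infinitely many primes.

Thus $\varphi$ holds in all $\QQ_p$ if and only if it holds for all $p\le B'$. It holds for all but finitely many $p$ if and only if it holds for $B<p\le B'$. These primes are tested by Theorem~\ref{th:alg}. The statement for the fields $\FF_p$ follows in the same way from Proposition~\ref{pr:frob}.
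\end{proof}

\section{Positive characteristic}\label{se:pos}

Let $T_0=\{0,1\}$, and let $T_{k+1}$ be the power set of $T_k$. The {\df theory of finite types} consists of the true sentences whose variables $x^k$ range over the sets $T_k$ and whose atoms are $x^0=0$, $x^0=1$ and $x^k\in y^{k+1}$. By a theorem of Meyer, it is not decidable in elementary time (see \cite{St,Ma}).

We interpret this theory in every large enough field $F$ of characteristic $p$ with a definable additive subgroup $H$ of index $p$. Bilinear forms such as the one below are known to produce the independence property and its higher analogues \cite{Du,He}. What we need from them is a different feature. Write $\langle A\rangle$ for the $\FF_p$-span of $A$.

\begin{lemma}\label{le:span}
For every finite set $A\subseteq F$,
\[
\langle A\rangle=\big\{b\in F:\ \forall x\ \big((\forall a\in A\ \ ax\in H)\to bx\in H\big)\big\}.
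\]
\end{lemma}

\begin{proof}
Let $\chi:F\to\FF_p$ be additive with kernel $H$. The map sending $b$ to the linear form $x\mapsto\chi(bx)$ is $\FF_p$-linear and injective. A linear form vanishes on the common kernel of finitely many others if and only if it is a linear combination of them.
\end{proof}

We call $c\in F\setminus A$ {\df good} for $A$ if the elements $1/(c-a)$, $a\in A$, are linearly independent over $\FF_p$. In that case we put
\[
A^c=\Big\{\sum_{a\in I}\frac1{c-a}\ :\ I\subseteq A\Big\},
\]
and we identify $A^c$ with the power set of $A$.

\begin{lemma}\label{le:power}
Let $A\subseteq F$ be finite and non-empty. If $|F|>|A|\,p^{|A|}$, some $c$ is good for $A$. Moreover goodness, the set $A^c$, and the membership relation between $A$ and $A^c$ are defined by fixed formulas in $c$ and in predicates for $A$ and $H$.
\end{lemma}

\begin{proof}
A non-trivial combination $\sum n_a/(c-a)$ is a non-zero rational function of $c$, with fewer than $|A|$ zeros. There are fewer than $p^{|A|}$ such combinations, which proves the first point.

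By Lemma~\ref{le:span}, the spaces
\[
V=\langle1/(c-a):a\in A\rangle,\qquad V_a=\langle1/(c-a'):a'\in A,\ a'\ne a\rangle
\]
are uniformly definable. An element $c\notin A$ is good if and only if $1/(c-a)\notin V_a$ for all $a\in A$. In that case $b\in A^c$ if and only if $b\in V$ and, for every $a\in A$, either $b$ or $b-1/(c-a)$ lies in $V_a$. Finally $a$ is a member of $b$ if and only if $b\notin V_a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:C}]
Put $A_0=\{0,1\}\subseteq F$ and $A_{i+1}=A_i^{c_i}$. If each $c_i$ is good for $A_i$, the sets $A_0,\dots,A_k$ with their membership relations are isomorphic to $T_0,\dots,T_k$. By Lemma~\ref{le:power}, these sets and relations, and the goodness of the $c_i$, are defined by formulas of length $2^{O(k)}$. Here the constants may depend on $p$.

Let $\sigma$ be a sentence of the theory of finite types, with types at most $k$. Let $\sigma^H$ say that, for all $c_0,\dots,c_{k-1}$ which are successively good, $\sigma$ holds in $A_0,\dots,A_k$. It is computed from $\sigma$ in elementary time. If $\sigma$ is true, then $\sigma^H$ holds in $F$. If $\sigma$ is false and $F$ is large enough, for instance infinite, then $\sigma^H$ fails in $F$.

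In a finite field of characteristic $p$, the subgroup $H=\{y^p-y\}$ has index $p$. So $\sigma$ is true if and only if all finite fields satisfy ``if $p=0$ then $\sigma^H$''. This proves the second assertion, already for one fixed characteristic.

Now let $F=\FF_q((t))$, of characteristic $p$. For $s\in F$ consider the subgroup
\[
H_s=\big\{y_0^p-y_0+sy_1^p+\dots+s^{p-1}y_{p-1}^p\ :\ y_0,\dots,y_{p-1}\in F\big\},
\]
which is studied in \cite{Ku}. We check that $H_t$ is the kernel of $\sum f_it^i\mapsto\mathrm{Tr}_{\FF_q/\FF_p}(f_0)$. It is clearly contained in this kernel. It contains the constants of trace zero and, by Hensel's lemma, the ideal $t\FF_q[[t]]$. It contains every monomial $ft^{-i}$ with $f\in\FF_q$ and $p\nmid i$. Since $y^p\equiv y$ modulo $H_t$, induction on $i$ extends this to all $i>0$. So $H_t$ has index $p$.

The condition that $H_s$ has index $p$ is first order in $s$. Hence $\sigma$ is true if and only if $F$ satisfies the following sentence of the language of rings: for every $s$ such that $H_s$ has index $p$, $\sigma^{H_s}$ holds. This proves the first assertion.
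\end{proof}

\begin{corollary}
\begin{enumerate}
\item The cardinality of a finite subset of $\FF_q((t))$, defined with parameters by a formula of length $L$, has no elementary bound in $L$. In particular, no cell decomposition or triangulation over $\FF_q((t))$ in which finite cells are points can have an elementary number of cells.
\item For each $p$, the set of sentences true in all finite extensions of $\QQ_p$ is not decidable in elementary time.
\end{enumerate}
\end{corollary}

\begin{proof}
The set $A_k$ has $|T_k|$ elements and a definition of length $2^{O(k)}$, which gives (1). The residue fields in (2) are uniformly interpretable, and they range over all finite fields of characteristic $p$.
\end{proof}

\end{document}
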